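\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,euscript}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cl}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\eP}{\EuScript P}
\newcommand{\eQ}{\EuScript Q}
\newcommand{\lb}{\lambda}
\newcommand{\esi}{\varepsilon}
\newcommand{\exc}{\mathsf{ex}}
\newcommand{\df}{\mathsf{def}}
\newcommand{\fin}{\mathsf{in}}
\newcommand{\fout}{\mathsf{out}}
\newcommand{\ba}{\boldsymbol a}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\vskip1ex

\title[Symmetric chains in weight posets]
{Symmetric chain decompositions of weight posets for spinor representations and exterior powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

\noindent
Let $\eP$ be the set of weights of an irreducible weight multiplicity free representation of a simple Lie algebra, equipped with the root order. Panyushev \cite[\S\,2]{pa} lists these posets up to isomorphism. Besides three sporadic posets and the very simple posets $\eP(\mathbf D_n,\varpi_1)$, there are two series:
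\[
 L(m,n)\simeq \eP(\mathbf A_{m+n-1},\varpi_m)\simeq\eP(\mathbf A_n,m\varpi_1),\qquad
 M(n)\simeq\eP(\mathbf B_n,\varpi_n)\simeq\eP(\mathbf D_{n+1},\varpi_{n+1}).
\]
Here $L(m,n)$ is the lattice of partitions contained in an $m\times n$ rectangle, and $M(n)$ is the lattice of partitions into distinct parts not exceeding $n$.

A saturated chain in a graded poset of rank $R$ is {\it symmetric\/} if the ranks of its ends add up to $R$. A partition of the poset into such chains is a {\it symmetric chain decomposition\/} (\textsf{scd} for short). In 1980, Stanley \cite{st} deduced from the hard Lefschetz theorem that $L(m,n)$ and $M(n)$ are rank unimodal and strongly Sperner. He asked whether they admit an \textsf{scd}, which would imply both properties.

Decompositions of $L(m,n)$ were found for $m=3,4$ by Riess, Lindstr\"om and West \cite{ri,li,we}, and for $m=5,6$ by Wen \cite{w5,w6}. For general $m$, O'Hara \cite{oh} decomposed a poset with the same levels but more relations; see also Dhand \cite{dh}. For $M(n)$, decompositions seem to be known only for small $n$. A recent account of both questions is given by Dorward \cite{do}. We prove the following.

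\begin{thm}\label{thm:M}
The lattice $M(n)$ has an \textsf{scd} for all sufficiently large $n$.
\end{thm}

\begin{thm}\label{thm:L}
For every $\Gamma\ge1$ there is $m_0$ such that $L(m,n)$ has an \textsf{scd} whenever $m_0\le m\le n\le\Gamma m$. In particular, $L(n,n)$ has an \textsf{scd} for all sufficiently large $n$.
\end{thm}

\noindent
Hence, outside type $\mathbf A$, all but finitely many irreducible weight multiplicity free representations of simple Lie algebras have a weight poset with an \textsf{scd}. The theorems do not settle Stanley's questions completely: we give no numerical thresholds, and we do not treat rectangles with unbounded ratio of sides.

The chains are built from the middle level outwards, as in the theorem of Anderson and Griggs on posets with the normalised matching property \cite{an,gr}. Our lattices lack that property. We show that it holds, with a margin, for all sets that are not too small, and that small sets obey other inequalities which serve equally well. The main point is a weighted count of edges in the Hasse diagram, based on G\"artner's discrete Cole--Hopf transform \cite{ga}. These estimates fail in a bounded number of levels at each end. To pass those levels we use absorption, in the spirit of \cite{rrs}: we lay in advance a family of chains whose ends can be permuted, and then arrange that all other chains stop in time.

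The paper is organised as follows. Notation and some easy estimates are collected in \S\,\ref{sec:gen}. An isoperimetric inequality for two adjacent levels is proved in \S\,\ref{sec:iso}, and nearly uniform flows between these levels are constructed in \S\,\ref{sec:flow}. They are used to bound shadows in \S\,\ref{sec:shad}. The chains are constructed in \S\,\ref{sec:chains}.

\section{Generalities}\label{sec:gen}

\subsection{Diagrams, words, edges}
Fix $\Gamma$. Throughout, $\eP$ is either $L(m,n)$ with $m\le n\le\Gamma m$ ({\it case} L) or $M(n)$ ({\it case} M, where we set $m=n$). Its rank is $R$. An element $\lb$ is a diagram with boxes $(i,j)$, $i,j\ge0$, and its rank $|\lb|$ is the number of boxes. In case M the diagram is shifted ($i\le j$), and $\tilde\lb$ denotes its union with the transpose. Complementation $\lb\mapsto\lb^*$ is an anti-automorphism of $\eP$. Let $h_x=h_x(\lb)$ be the number of boxes with $j-i=x$. An edge of the Hasse diagram that adds such a box is {\it of type} $x$.

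We also regard $\lb$ as a word of {\it particles\/} and {\it holes}. In case L the sites are the integers $-m<x\le n$, and the particles sit at $\lb_i-i+1$, $1\le i\le m$. In case M the sites are $1,\dots,n$, and the particles sit at the parts $\lb_i$. An edge of type $x$ moves a particle from $x$ to $x+1$; in case M, an edge of type $0$ creates a particle at $1$. A site is {\it displaced\/} if its letter differs from that of the empty diagram. The {\it corners\/} of $\lb$ are the types of the edges at $\lb$. Addable and removable corners alternate, and their total number is $\deg\lb$.

If $\nu$ is a Young diagram in the whole quadrant and $v(i,j)=a\,ij+bi+b'j+e$, then induction on $|\nu|$ gives
\begin{equation}\label{eq:tel}
 \sum_{(i,j)\text{ addable}}v(i,j)-\sum_{(i,j)\text{ removable}}v(i+1,j+1)=e-a|\nu| .
\end{equation}
For shifted diagrams and $b=b'$ we apply this to $\tilde\nu$ and divide by two. Diagonal boxes then have weight $1/2$.

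\subsection{Levels and shadows}
Let $\eP_k$ be the level of rank $k$, and let $\partial^+$, $\partial^-$ denote upper and lower shadows. For $k\le(R+1)/2$, $X\subset\eP_{k-1}$ and $Z\subset\eP_k$, set
\begin{gather*}
 K=\sqrt k,\qquad \ell_k=\#\eP_k,\qquad d=\ell_k-\ell_{k-1},\qquad \delta=d/\ell_k,\\
 \exc(X)=\#\partial^+X-\#X,\qquad \df(Z)=\max_{Z'\subset Z}(\#Z'-\#\partial^-Z').
\end{gather*}
By \cite{st}, $\eP_{k-1}$ can be matched into $\eP_k$ along edges, i.e., $\exc(X)\ge0$. The {\it density\/} of a subset of a level is its cardinality divided by that of the level.

In \S\S\,\ref{sec:gen}--\ref{sec:shad}, $k$ is sufficiently large. The letters $c,C$ denote positive constants that may change from line to line and never depend on $m,n,k$. Replacing $m,n$ by $\min(m,k),\min(n,k)$ does not affect the ranks $\le k$. So in these sections we assume that $cK\le m\le n\le k$.

If $|\lb|\le k$, then
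\begin{equation}\label{eq:sum}
 \sum_{x\text{ displaced}}|x|\le k,\qquad \sum_{x\text{ corner}}|x|\le Ck .
\end{equation}
Hence $\deg\lb$, all $h_x$, and the number of displaced sites are at most $CK$. Since $\lb$ is determined by its corners, we also obtain
\begin{equation}\label{eq:thin}
 \#\{\lb : |\lb|\le k,\ \deg\lb\le D\}\le\exp\bigl(CD\log(2K/D)\bigr)\qquad(1\le D\le K).
\end{equation}
The Hasse diagram is a subgraph of a cube. By the edge-isoperimetric inequality for cubes,
\begin{equation}\label{eq:cube}
 \text{any $z$ elements of $\eP$ span at most $z\log_2z$ edges.}
\end{equation}

\begin{lm}\label{lm:d}
If $k\le R/2$, then $d\ge e^{cK}$.
\end{lm}
\begin{proof}
In case L, Pak and Panova \cite[Theorem\,1.2]{pp} prove that $d\ge c\,2^{\sqrt s}s^{-9/4}$, where $s=\min(2k,m^2)$, whenever $n\ge m\ge8$ and $2\le k\le mn/2$.

In case M we have $d(n,k)=d(n-1,k)+d(n-1,k-n)$. By unimodality, we may therefore take the least $n$ with $k\le R/2$. Then $j=(R+1)/2-k$ lies in $[1/2,n]$, and (cf.\ \cite{or})
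\[
 d=\frac{2^n}{\pi}\int_{-\pi}^{\pi}\sin(j\theta)\sin(\theta/2)\prod_{i=1}^n\cos(i\theta/2)\,d\theta .
\]
The integrand is non-negative for $|\theta|\le1/n$, and this range contributes at least $cn^{-9/2}$. Elsewhere the product is $O(e^{-cn})$.
\end{proof}

We say that $\lb$ is {\it $t$-confined\/} if $h_x=0$ for $|x|\ge t$.

\begin{lm}\label{lm:cut}
Let $t\ge3$. The elements of $\eP_k$ that are not $t$-confined and have no corner within distance $2$ of $\pm t$ can be matched to elements of $\eP_{k-1}$ that are not $t$-confined.
\end{lm}
\begin{proof}
Put $s=t$ if $h_t>0$, and $s=-t$ otherwise. Remove the nearest corner to the right of $s$ if $s$ is a hole, and the nearest corner to the left if $s$ is a particle. This preserves $h_{\pm t}$ and the letter at $s$, so the move can be recovered from its result.
\end{proof}

\subsection{Product measures}\label{subs:prod}
Put $r=2$, $\ba_x=(1,x/K)$ in case L, and $r=1$, $\ba_x=x/K$ in case M. Regard words as $0/1$-vectors $y$, with $1$ for a particle. Let $\Pi$ be the polytope of all $y$ with coordinates in $[0,1]$ that have rank $k-\frac12$ and, in case L, coordinate sum $m$. It is cut out of the cube by an equation $\sum y_x\ba_x=\boldsymbol c$.

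For $\theta\in\mathbb R^r$, let $\mathbb P_\theta$ be the product measure in which $x$ is a particle with probability $p_x=(1+e^{\theta\cdot\ba_x})^{-1}$. The function
\[
 \Psi(\theta)=\prod_xp_x^{y_x}(1-p_x)^{1-y_x}
\]
does not depend on $y\in\Pi$ and is log-concave. Let $\theta^0$ be its maximum point. Under $\mathbb P_{\theta^0}$ the mean of $\sum y_x\ba_x$ is $\boldsymbol c$, so $\theta^0_r\ge0$. In case L, the mean numbers of displaced particles and displaced holes are equal, which forces $\theta^0_1=O(1)$. The mean rank is then of order $\min(n,K/\theta^0_r)^2$. Consequently
\begin{equation}\label{eq:theta}
 |\theta^0|\le C,\qquad\text{and}\qquad\theta^0_r\ge c\ \text{ if } n\ge C_0K
\end{equation}
for a suitable constant $C_0$. Near $\theta^0$, the Hessian of $-\log\Psi$ is at least $cK$. Thus, if $I=\int\Psi\,d\theta$, then the integral of $(1+|\theta|)\Psi$ outside any fixed ball centred at $\theta^0$ is at most $e^{-cK}I$.

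\section{An isoperimetric inequality for adjacent levels}\label{sec:iso}

\noindent
Give an edge of type $x$ the weight
\[
 w_x=\Bigl(1+\frac{|x|}K\Bigr)\min\Bigl(1,\frac{n-x}K,\frac{m+x}K\Bigr).
\]
For a function $f$, let $B_t(f)$ be the sum of $w_x|f(\mu)-f(\lb)|$ over the edges $(\lb,\mu)$ between the ranks $k-1-t$ and $k-t$. In this section $\esi>0$ is fixed, and constants may depend on it.

\begin{thm}\label{thm:iso}
Let $f:\eP_{k-1}\cup\eP_k\to\{0,1\}$, and let $X=f^{-1}(1)\cap\eP_{k-1}$ have density $\rho\le3/4$. If $\#X\ge e^{\esi K}$, then $B_0(f)\ge cK^{-1}\log(1/\rho)\,\#X$.
\end{thm}

We first extend $f$ to the lower ranks, and then lift it to a product space. By \eqref{eq:thin}, there is $\esi'>0$ such that at most $e^{\esi K/4}$ elements of rank $\le k$ have degree below $3\esi'K$. Elements of degree below $\esi'K$ are called {\it thin}. Write $B=B_0(f)$ and $E_0=e^{\esi K/2}$.

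\begin{lm}\label{lm:ext}
For a small constant $c_1$, there is a set $S$ of elements of rank $<k$ such that
\begin{itemize}
\item[(i)] $\sum_{1\le t\le3n}(1+t/K)^6B_t(1_S)\le CKB+E_0$;
\item[(ii)] for $1\le t\le c_1K$, the level $\eP_{k-1-t}$ has at least $c\,\#X-CB-E_0$ elements in $S$ and at least $c\,\ell_{k-1}-CB-E_0$ elements outside $S$.
\end{itemize}
\end{lm}
\begin{proof}
Describe $\lb$ by the multiset of its {\it lengths}, which are the numbers $\lb_i$ in case L and $\lb_i+i-1$ in case M. An edge increases one length by $1$ or, in case M, adjoins a new smallest length. The sum of the lengths is at most $2k$. Let $A(\lb)$ be the set of lengths of $\lb$ that lie between $c_1K$ and $\min(C_1K,n-2c_1K)$. For $c_1$ small and $C_1$ large, $\#A(\lb)\ge cK$ unless $\lb$ is thin. Let $\lb[j,t]$ be obtained by replacing one length $j$ with $j+t$.

Suppose that $f$ is already defined on the ranks $s$ and $s+1$, with values in $[0,1]$, and let $B'$ be its weighted edge sum there. For $|\lb|=s-t$, $1\le t\le t_0$, define $f(\lb)$ as the mean of $f(\lb[j,t])$ over $j\in A(\lb)$; put $f(\lb)=0$ if $\lb$ is thin. Here $t_0=\lfloor C_2K\rfloor$ if $n\ge(C_1+C_2+1)K$, where $C_2$ is a large constant, and $t_0=\lfloor c_1K\rfloor$ otherwise. We claim that the weighted edge sum between the ranks $s-t$ and $s-t+1$ is at most
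\begin{equation}\label{eq:round}
 \frac{CK}{K+t}\,B'+K^Ce^{\esi K/4},
\end{equation}
with $C$ independent of $C_2$.

The second term accounts for the edges at thin elements. For any other edge $(\lb,\mu)$ and $j\in A(\lb)\cap A(\mu)$, the element $\mu[j,t]$ covers both $\lb[j,t]$ and $\mu[j,t-1]$. Note that increasing a length $l\in[c_1K,n-c_1K]$ is an edge of weight at least $cl/K$. There are three contributions.

\textbullet\ The edge $(\lb[j,t],\mu[j,t])$ has weight comparable with that of $(\lb,\mu)$, and it occurs with coefficient $O(1/K)$. A given edge arises in at most $Ck/(K+t)$ ways, since $j+t$ must be one of its lengths.

\textbullet\ The edge $(\mu[j,t-1],\mu[j,t])$ has weight at least $c(K+t)/K$ and determines $j$ and $\mu$. It occurs with coefficient $O(1/K)$, and the edges at $\mu$ have total weight $O(K)$.

\textbullet\ The sets $A(\lb)$ and $A(\mu)$ may differ. A given length of a given element is lost along $O(1)$ edges, each of weight $O(1)$. So it remains to bound the sum of $K^{-2}|f(\nu[j,t'])-f(\nu[j',t'])|$ over $t'\in\{t-1,t\}$, $|\nu|=s-t'$ and distinct $j,j'\in A(\nu)$. Join these two elements by alternately increasing the second modified length and decreasing the first. Let $l$ be the length that changes along an edge of this path, and $l'$ the other one. Then $l+l'=j+j'+t+O(1)$. Given the edge, there are $O(K)$ choices for $j$ and $O(K)$ choices for $l'$, and these determine $j'$ and $\nu$ up to $O(1)$ possibilities. If $l\ge t/2$, the edge has weight at least $c(K+t)/K$. If $l<t/2$, there are only $Ck/(K+t)$ choices for $l'$.

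This proves \eqref{eq:round}. Start with $s=k-1$ and repeat the procedure from the two lowest ranks reached. If $t_0=\lfloor C_2K\rfloor$, every round at least halves the main term. Otherwise $O(1)$ rounds reach the depth $3n$. Hence $B_t(f)\le Ce^{-ct/K}B+K^Ce^{\esi K/4}$ for $t\le3n$. Averaging over $u\in[1/3,2/3]$, we find a set $S=\{f\ge u\}$ satisfying (i).

Now let $t\le c_1K$. An element of $\eP_{k-1}$ of degree at least $3\esi'K$ equals $\lb[j,t]$ for at least $cK$ pairs with $\lb$ not thin and $j\in A(\lb)$. Therefore $\sum f\ge c\,\#X-E_0$ and $\sum(1-f)\ge c\,\ell_{k-1}-E_0$ on $\eP_{k-1-t}$. The third estimate above also shows that $\sum f(1-f)\le CB$ on this level. This gives (ii).
\end{proof}

Let $U_x$ be independent random variables with $\mathbb P(U_x>u)=(1+e^u)^{-1}$, and let $y(U)$ be the vertex of $\Pi$ that maximises $\sum U_xy_x$. (This is a variant of order sampling \cite{ro}.) Every vertex $y$ has a set $J$ of exactly $r$ fractional coordinates. By linear programming duality, $y$ is optimal if and only if, for some $\theta$, the difference $U_x-\theta\cdot\ba_x$ vanishes on $J$, is $\ge0$ where $y_x=1$, and is $\le0$ where $y_x=0$. Therefore
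\begin{equation}\label{eq:cell}
 \mathbb P\bigl(y(U)=y\bigr)=|\det(\ba_j)_{j\in J}|\int\prod_{j\in J}p_j(1-p_j)\prod_{x\notin J}p_x^{y_x}(1-p_x)^{1-y_x}\,d\theta .
\end{equation}
Let $\lfloor y\rfloor$ be the least element of $\eP$ that agrees with $y$ outside $J$. Its rank is less than $k$.

\begin{cl}\label{cl:typ}
A set of words of\/ $\mathbb P_{\theta^0}$-measure $p$ has density at most $K^Cp$ in $\eP_k$. In particular, the elements that are not $t$-confined have density at most $K^Ce^{-ct/K}$.
\end{cl}
\begin{proof}
The integrand in \eqref{eq:cell} is at most $\Psi$. Summing over the vertices gives $1\le K^C\ell_kI$. Also $I\le C\Psi(\theta^0)$, and each element of $\eP_k$ has measure at least $c\Psi(\theta^0)$. For the last assertion use \eqref{eq:theta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Since $\log(1/\rho)\le CK$, we may assume that $B/\#X$ is smaller than any prescribed constant. Put $g(U)=1_S(\lfloor y(U)\rfloor)$ and $q=\mathbb Eg$.

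Let $\lb\in\eP_{k-1-t}$, $t\le c_1K$, be not thin. Then $\lb=\lfloor y\rfloor$ for at least $cK^r$ vertices $y$ with $J\subset[-CK,CK]$ and determinant at least $c$. Each of them has probability at least $cI$. By Lemma~\ref{lm:ext}(ii), we have $q\ge cIK^{r+1}\#X$ and $1-q\ge cIK^{r+1}\ell_{k-1}$. Hence
\begin{equation}\label{eq:low}
 \operatorname{Ent}g=q\log(1/q)\ge cIK^{r+1}\log(1/\rho)\,\#X .
\end{equation}

Entropy is subadditive \cite[Theorem\,4.10]{blm}: $\operatorname{Ent}g\le\sum_i\mathbb E\operatorname{Ent}_ig$, where $\operatorname{Ent}_i$ is taken in the variable $U_i$ alone. As a function of $U_i$, $g$ is piecewise constant. Considering the jump nearest to $0$, we see that $\operatorname{Ent}_ig\le C\sum(1+|u|)e^{-|u|}$, the sum being over the jumps $u$. At a jump, two vertices $y,y'$ are optimal, and $U_x=\theta\cdot\ba_x$ on a set $J^+=J\cup\{i\}$ of $r+1$ sites, outside which $y=y'$. Computing as in \eqref{eq:cell}, we obtain
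\begin{equation}\label{eq:ent}
 \operatorname{Ent}g\le C\sum\int(1+|\theta|)\prod_{j\in J^+}\Bigl(1+\frac{|j|}K\Bigr)\cdot
 \Bigl[\prod_{j\in J^+}p_j(1-p_j)\prod_{x\notin J^+}p_x^{y_x}(1-p_x)^{1-y_x}\Bigr]d\theta .
\end{equation}
The sum is over the sets $J^+$ and the words outside $J^+$ that admit two such vertices with $1_S(\lfloor y\rfloor)\ne1_S(\lfloor y'\rfloor)$.

Fix a term. Both $\lfloor y\rfloor$ and $\lfloor y'\rfloor$ can be brought to the least element with the given letters outside $J^+$ by steps of the following kind. In case L, a particle at $j\in J^+$ is exchanged with a hole at $j'\in J^+$, $j'<j$. In case M, a particle at $j\in J^+$ is deleted. Each step is a descending path in two stages: first slide the particle down to $j'$ (or to $1$, and delete it), and then slide the hole up to $j$. Hence some step, starting at an element $\zeta$, contains an edge $e$ with exactly one end in $S$. Let $e$ have type $x$ and join the ranks $k-1-t$ and $k-t$; then $1\le t\le3n$. The element $\zeta$ is determined by $e$, $j$, $j'$ and the stage.

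The square bracket in \eqref{eq:ent} is at most $\Psi(\theta)$. It also equals $\mathbb P_\theta(\zeta)$ times the probabilities of the letters opposite to those of $\zeta$ on $J^+$. By \eqref{eq:theta}, in a small ball centred at $\theta^0$ it is therefore at most $C\Psi(\theta)\prod e^{-c(|l|-t)_+/K}$, the product being over the sites $l\in J^+$ not displaced in $\zeta$. The part of the integral outside the ball is $O(e^{-cK}I)$ and will not matter.

We now fix $e$ and sum over $J^+$, each site $l$ carrying the factor $1+|l|/K$. Put $A=(1+t/K)^2$.

\textbullet\ A site that is not displaced in $\zeta$ contributes $O(KA)$, thanks to the exponential factor.

\textbullet\ Once $j,j'$ are chosen, any other displaced site contributes $O(K)$, by \eqref{eq:sum}.

\textbullet\ If $j$ is displaced, then $x<j\le\min(n,x_++t+CK)$, because the rank drops each time the particle passes a hole. This contributes $O(KAw_x)$ for $x\ge0$, and $O(KA)$ for $x<0$.

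\textbullet\ If $j'$ is displaced, then $-m<j'\le x$. In the first stage, $j'$ is a displaced site of the word at $e$. In the second stage, $|j'|\le(-x)_++t+CK$. This contributes $O(KAw_x)$ for $x<0$, and $O(KA)$ for $x\ge0$.

Finally, $j$ is displaced if $x\ge0$, and $j'$ is displaced if $x<0$. Thus $e$ contributes at most $CIK^{r+1}A^3w_x$ to \eqref{eq:ent}. By Lemma~\ref{lm:ext}(i), $\operatorname{Ent}g\le CIK^{r+1}(KB+E_0)$. Comparison with \eqref{eq:low} completes the proof.
\end{proof}

\section{Flows between adjacent levels}\label{sec:flow}

\noindent
A {\it flow\/} is a non-negative function on the edges between $\eP_{k-1}$ and $\eP_k$. Its sum over the edges at $\lb\in\eP_{k-1}$ is $\fout(\lb)$, and its sum over the edges at $\mu\in\eP_k$ is $\fin(\mu)$. The normalised matching property means that there is a flow with $\fout=1$ and $\fin=1-\delta$.

\subsection{Normalising a system of rates}
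Suppose that numbers $v(\lb,x)\ge0$ are given for $|\lb|\in\{k-1,k\}$ and $-m\le x\le n$. The {\it rate\/} $\hat v(\lb,x)$ of the edge of type $x$ with lower end $\lb$ is $v(\lb,x)$, except that it is halved for $x=0$ in case M. Let $T(\lb)$ be the total rate of the edges going up from $\lb$. Given $\beta\ge0$, put
\[
 \Delta(\mu)=T(\mu)-e^\beta\cdot(\text{total rate of the edges going down from }\mu).
\]
Let $\kappa\ge1$, and let $V_x$ be a non-decreasing function of $|x|$ with $V_{x\pm1}\le CV_x$. We assume that $\beta\le C/\kappa$ and
\begin{equation}\label{eq:lip}
 v(\lb,x)\le V_x,\quad |v(\lb,x+1)-v(\lb,x)|\le\frac{CV_x}\kappa,\quad
 \sum_{y\text{ corner of }\mu}|v(\lb,y)-v(\mu,y)|\le\frac{CV_x}\kappa ,
\end{equation}
the last for each edge $(\lb,\mu)$ of type $x$. Let $V$ bound $V_x$ at all corners of the elements under consideration.

Simply dividing the rates by $T$ is not accurate enough. Put $\varphi_a(t)=\sum_{j\le a}(-t)^j/j!$, so that $\varphi_a'=-\varphi_{a-1}$. For an addable corner $x$ of $\lb$, let $\varphi_{\lb,x}=\varphi_a$, where $a$ is the length of the run of particles ending at $x$. In case M and for $x=0,1$, we take $\varphi_{\lb,x}(t)=(1-t/2)^2$ instead. Define
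\begin{equation}\label{eq:F}
 W_t(\lb)=\prod_{x\text{ addable}}\varphi_{\lb,x}\bigl(t\hat v(\lb,x)\bigr),\qquad
 F(\lb,x)=-\int_0^{1/2V}W_t(\lb)\,\frac{d}{dt}\log\varphi_{\lb,x}\bigl(t\hat v(\lb,x)\bigr)\,dt .
\end{equation}

\begin{lm}\label{lm:norm}
The flow $F$ satisfies $1-e^{-T/4V}\le\fout\le1$ and $F(\lb,x)\ge c\,v(\lb,x)/(T(\lb)+V)$. If $T=T(\mu)\ge V$, then $\int W_t(\mu)\,dt$ is of order $1/T$, and
\[
 e^\beta\fin(\mu)=1-\Delta(\mu)\int_0^{1/2V}W_t(\mu)\,dt
 +O\Bigl(e^{-T/4V}+\frac1{\kappa T^2}\sum_{x\text{ \rm corner}}V_x^2+\frac{V_*^2}{T^2}\Bigr).
\]
Here $V_*=V$. In case {\rm M}, and also when $v(\,\cdot\,,-m)=0$, one can take $V_*=V_0$.
\end{lm}
\begin{proof}
We have $e^{-2tT}\le W_t\le e^{-tT/2}$ and $\sum_xF(\lb,x)=1-W_{1/2V}(\lb)$. This gives all assertions but the formula for $\fin(\mu)$.

Consider a run of particles $[x+1,x']$ of $\mu$, of length $a$, and let $\lb$ be obtained by removing the corner $x$. Put $v^-=v(\lb,x)$ and $v^+=v(\mu,x')$, with $v^+=0$ if $x'=n$. Put $q=(\varphi_{a-1}/\varphi_a)(tv^+)=1+O((tv^+)^a)$. The run contributes $v^+qW_t(\mu)$ to $-\frac d{dt}W_t(\mu)$.

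Differentiation in \eqref{eq:F} shortens the run of $\lb$ ending at $x$ by one. So the integrand of $F(\lb,x)$, divided by $v^-$, has the same factors $\varphi$ as $qW_t(\mu)$, with slightly different arguments. By \eqref{eq:lip}, the integrand equals $v^-qW_t(\mu)e^{\xi}$ with $\xi=O(tV_x/\kappa)$. Therefore $e^\beta\fin(\mu)-1+W_{1/2V}(\mu)$ equals
\begin{equation}\label{eq:runs}
 \int W_t(\mu)\Bigl\{-\Delta(\mu)+\sum_{\text{runs}}\bigl[(e^\beta v^--v^+)(q-1)+e^\beta v^-q(e^\xi-1)\bigr]\Bigr\}dt ,
\end{equation}
apart from boundary terms. Since $e^\beta v^--v^+=O(a(V_x+V_{x'})/\kappa)$ for $x'<n$, the sum is $O(t\sum V_x^2/\kappa)$.

In case L, the only exception is a run starting at the first site. It has $v^-=0$ and adds $O(tV^2)$ to the expression in braces; if $v(\,\cdot\,,-m)=0$, it obeys the general estimate. In case M, the edges of types $0,1,2$ and the run starting at $1$ add a further $O(tV_0^2)$.
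\end{proof}

\subsection{Two nearly uniform flows}
Put $N_1=K\log^2K$ and $N_2=K^{1.9}$. We keep the meaning of ``thin'', with $\esi'$ small.

\begin{prop}\label{prop:flow}
We have $\delta\le C/K$, and $\delta\ge c/K$ if $n\ge C_0K$ and $C_0$ is large. For each sign $\pm$, there is a flow with the following properties.
\begin{itemize}
\item[(i)] We have $\fout\le1$, and $\fout(\lb)\ge1-K^{-10}$ unless $\lb$ is thin. An edge of type $x$ carries at least $cw_xK^{-1.1}$, and at least $cw_xK^{-1}$ if $|x|\le N_2$.
\item[(ii)] Let $\mu$ be not thin and, for the sign $-$, be $N_2$-confined. Then $\pm k(\fin(\mu)-1+\delta)$ is at most $C\log^2K$. It is at most $C$ outside a set of density $\exp(-K^{1/3})$, and at most $o(1)$ outside a set of density $K^{-10}$.
\end{itemize}
\end{prop}
\begin{proof}
1) {\it The transform.} In case M we extend $h_x$, and all functions below, evenly to $[-n,n]$. For $\beta>0$, put $u=e^{\beta/2}$, $Z_x(\lb)=u^{2h_x+|x|}$, and $(\mathcal Lf)_x=(u+u^{-1})f_x-f_{x-1}-f_{x+1}$. The exponent $2h_x+|x|$ changes by $\pm1$ from one $x$ to the next. Hence
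\begin{equation}\label{eq:CH}
 (\mathcal LZ)_x=(u-u^{-1})Z_x\cdot(1_{x\text{ removable}}-1_{x\text{ addable}})\qquad(-m<x<n).
\end{equation}
Let $Z^0_x=u^{2h^0_x+|x|}$ solve $\mathcal LZ^0=0$ with $h^0_{-m}=h^0_n=0$. As $\beta$ goes from $0$ to $\infty$, the sum $\sum h_x^0$ (over $x\ge0$ in case M) goes from $R/2$ to $0$. Choose $\beta$ so that this sum is $k-1$.

The maximum principle gives $u^{|x|}\le Z^0_x\le u^x+u^{-x}$, whence $\beta\le C/K$. For $s=\min(m,\lfloor1/\beta\rfloor)$, it also gives $Z^0_x\ge2u^s/(u^s+u^{-s})$ on $[-s,s]$, whence $k\ge cs^2$. Thus $\min(n,1/\beta)$ is of order $K$. Moreover, $Z_x$ and $Z^0_x$ are of order $u^{|x|}$.

2) {\it The rates.} Let $\omega_y=1$ for $|y|\le N_1$, let $\omega_y=1\mp\frac12$ for $N_1<|y|\le N_2$, and let $\omega_y=0$ otherwise. In case M we take $\omega_0=2$. Put
\[
 b_y(\lb)=\omega_y(u-u^{-1})\frac{h^0_y-h_y}{Z^0_y-Z_y},\qquad
 v(\lb,x)=Z_x(\lb)\sum_y\mathcal G(x,y)\,b_y(\lb),
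\]
where $\mathcal G$ is the inverse of $\mathcal L$ with zero boundary values. Here $b_y$ is a smooth function of $h_y$. It has order $\omega_yu^{-|y|}$, and each differentiation gains a factor $O(1/K)$. For $x\le y$,
\[
 \mathcal G(x,y)=\mathcal G(y,x)=\frac{\sinh(\beta(m+x)/2)\,\sinh(\beta(n-y)/2)}{\sinh(\beta/2)\,\sinh(\beta(m+n)/2)} .
\]
This is of order $Ku^{x-y}\min(1,\frac{m+x}K)\min(1,\frac{n-y}K)$, and its first differences are $O(u^{x-y})$. So $v(\lb,x)$ is of order $K^2w_x\min(1,N_2/|x|)$, and changing one $h_y$ by $1$ changes $v(\lb,x)$ by $O(1)$ through $b_y$. It follows that \eqref{eq:lip} holds with $\kappa=K$, $V_x=CK(K+\min(|x|,N_2))$ and $V=CK^{2.9}$. By \eqref{eq:sum}, $T\le CK^3$; and $T\ge cK^3$ for elements that are not thin. Lemma~\ref{lm:norm} now gives (i).

If $\mu$ covers $\lb$ along an edge of type $x$, then $e^\beta v(\lb,x)=v(\mu,x)+O(1)$. Since $\mathcal L$ is symmetric, \eqref{eq:CH} yields
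\[
 \sum_xv(\mu,x)(1_{x\text{ addable}}-1_{x\text{ removable}})=\sum_y\omega_y(h^0_y-h_y).
\]
This is the reason for the choice of $b_y$: for $N_1$-confined $\mu$, the right-hand side depends only on $|\mu|$. In general we get $\Delta(\mu)=\sum_{|y|>N_1}(1-\omega_y)h_y+O(K)$, with $y>0$ in case M. So, for $\mu$ as in (ii),
\[
 \pm\Delta(\mu)\ge c\sum_{x\text{ corner},\ |x|>2N_1}|x|-CK .
\]
In Lemma~\ref{lm:norm}, a corner with $|x|>2N_1$ thus produces an error $O(K^{-3.1}|x|)$ and a term of the favourable sign of size at least $cK^{-3}|x|$. Hence
\begin{equation}\label{eq:Q}
 \pm(e^\beta\fin(\mu)-1)\le CK^{-2}Q(\mu),\qquad Q=1+K^{-3}\sum_{x\text{ corner},\ |x|\le2N_1}x^2\le C\log^2K .
\end{equation}
For $N_1$-confined $\mu$, the same bound holds for the absolute value.

3) {\it Concentration.} Let $\tilde O$ hide powers of $\log K$. Consider a function of $\tilde O(K)$ letters that is $\tilde O(1/K)$-Lipschitz for the Hamming distance. By the bounded differences inequality \cite[Theorem\,6.2]{blm} and Corollary~\ref{cl:typ}, it is within $K^{-1/4}$ of its $\mathbb P_{\theta^0}$-mean outside a subset of $\eP_k$ of density $\exp(-K^{1/3})$. This applies to $Q$, whose mean is $O(1)$.

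Now let $\mu$ be $N_1$-confined and not thin. All rates in \eqref{eq:runs} are then $\tilde O(K^2)$, and $\xi=tE_x+\tilde O(t^2K^3)$. Here $E_x$ is the sum of $v(\mu,y)-v(\lb,y)$ over the common addable corners $y$, plus $v(\mu,x-1)-v(\lb,x)$ if $x-1$ is addable for $\mu$. Expanding \eqref{eq:runs}, we get
\[
 e^\beta\fin(\mu)-1=-\frac\Delta T+\frac\Sigma{T^2}+\tilde O(K^{-3}),\qquad
 \Sigma=\sum_{\text{runs}}\bigl[e^\beta v^-E_x+1_{a=1}\,v^+(e^\beta v^--v^+)\bigr].
\]
In case M, the boundary adds to $\Sigma$ a multiple of $v(\mu,1)^2$, up to $\tilde O(K^3)$. For words beginning with $00$, $01$, $10$, $11$, the coefficients are respectively
\[
 -\tfrac12\cdot\tfrac14,\qquad-\tfrac12\cdot\tfrac14,\qquad
 \tfrac12(\tfrac12+\tfrac14)-\tfrac12,\qquad\tfrac12(-\tfrac12+\tfrac14).
\]
All four equal $-1/8$; the function $(1-t/2)^2$ was chosen for this purpose.

Take two such elements at Hamming distance $s$. Their numbers $h_y$ differ by at most $s$, and their words have the same local patterns except at $O(s)$ places. By the estimates of step 2, each of $\Delta/K$, $T/K^3$ and $\Sigma/K^4$ differs by $\tilde O(s/K)$. Extend these three functions to all words on $[-N_1,N_1]$ with the same Lipschitz constants, and apply the concentration statement. We conclude that $k(e^\beta\fin(\mu)-1)=\gamma+o(1)$ outside a set of density $K^{-10}$, where $\gamma$ does not depend on $\mu$. By \eqref{eq:Q}, $\gamma=O(1)$.

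Finally, $\sum\fin=\sum\fout$, and $\fin\le CK$ everywhere. Hence $e^\beta(1-\delta)=1+(\gamma+o(1))/k$. This proves (ii) and the bounds for $\delta$.
\end{proof}

\section{Shadows of large and small sets}\label{sec:shad}

\begin{prop}\label{prop:large}
For every small $\esi>0$ there is $c>0$ such that, with $\tau(z)=\frac ck\min(\log(\ell_k/z),\sqrt K)$,
\[
 \exc(X)\ge\delta\,\#\partial^+X+\tau(\#X)\,\#X,\qquad \#Z-\#\partial^-Z\le(\delta-\tau(\#Z))\,\#Z
\]
for all $X\subset\eP_{k-1}$ and $Z\subset\eP_k$ of cardinality at least $e^{\esi K}$ and density at most $2/3$.
\end{prop}
\begin{proof}
Let $X$ have density $e^{-\Lambda}$, and put $Y=\partial^+X$. We may assume that $\#Y\le2\,\#X$. For the flow with sign $+$, the difference $\sum_Y\fin-\sum_X\fout$ is the flow through the edges with exactly one end in $X\cup Y$. By Theorem~\ref{thm:iso} and Proposition~\ref{prop:flow}(i), this flow is at least $ck^{-1}\min(\Lambda,K^{0.7})\,\#X$. Indeed, for $\Lambda\le K^{0.8}$ the edges of type $|x|>N_2$ are negligible by Corollary~\ref{cl:typ}, and for larger $\Lambda$ we can afford the loss of $K^{0.1}$.

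The thin elements are negligible as well. The gain just found exceeds twice the error in Proposition~\ref{prop:flow}(ii). To see this, use the first bound there for $\Lambda\ge\log^3K$, the second for $C\le\Lambda\le\log^3K$ with $C$ large, and the third for $\Lambda\le C$. This proves the first inequality.

If all elements of $Z$ are $N_2$-confined, the same argument applies to $Z\cup\partial^-Z$ and the flow with sign $-$. Here we may assume that $\partial^-Z$ has density at most $3/4$ and cardinality at most $2\,\#Z$, and the flow shows that $\#\partial^-Z\ge\#Z/2$. We use this case with $\esi/2$ in place of $\esi$.

Let $Z$ be arbitrary, of density $e^{-\Lambda}$. We may assume that $n\ge N_2$, so that $\delta\ge c/K$. If $\Lambda\le K^{0.8}$, the elements that are not $N_2$-confined can be ignored. Otherwise, by \eqref{eq:sum}, there is $t\in[N_2/2,N_2]$ such that at most $CK^{-1.8}\#Z$ elements of $Z$ have a corner within distance $2$ of $\pm t$. Ignore these. Match the remaining elements that are not $t$-confined by Lemma~\ref{lm:cut}. To the $t$-confined elements apply the previous case, or ignore them if there are fewer than $e^{\esi K/2}$.
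\end{proof}

\begin{prop}\label{prop:small}
There are $c_0,C_3>0$ with the following property. For every $\alpha>0$ there is $\esi>0$ such that, for $X\subset\eP_{k-1}$ and $Z\subset\eP_k$ of cardinality $z=e^H$, where $2\le z\le e^{\esi K}$:
\begin{itemize}
\item[(i)] $\df(Z)\le\Phi(z):=z\min(C_3H/K,\ \alpha/H)$;
\item[(ii)] $\exc(X)\ge c_0z/H$ if $H\ge K^{0.1}$;
\item[(iii)] $\exc(X)\ge c_0z/H^2$ if $z\ge K^{0.01}$ and $H\le K^{0.1}$.
\end{itemize}
\end{prop}
\begin{proof}
Put $L=\log(2K/H)$ and $D=cH/L$. If $H\ge K^{0.1}$, then by \eqref{eq:thin} at most $\sqrt z$ elements have degree below $D$, and these can be ignored.

(i) If $Z'\subset Z$ and $\#\partial^-Z'\le\#Z'$, then the mean degree on $Z'$ is $O(H)$ by \eqref{eq:cube}. No element of $\eP_k$ is $t$-confined for $t\le K/2$. Lemma~\ref{lm:cut} with a random $t\in[3,K/2]$ gives the first bound.

For the second bound we may assume that $H\ge K^{0.1}$. Put $\kappa=AH$, where $A$ is large in terms of $\alpha$, and $N=K\sqrt\kappa$. Lemma~\ref{lm:cut} with a random $t\in[N/2,N]$ reduces us to $N$-confined elements, at the cost of $Cz/\kappa$. Let $v(\lb,x)$ be the value of
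\[
 ij+\kappa(i+j)+k/2
\]
at the first box outside $\lb$ on the diagonal $x$, and let $e^\beta=1+1/\kappa$. For small $\esi$, we have $(2\kappa+1)\deg\mu\le k/4$, and then \eqref{eq:tel} gives $\Delta\le0$. Conditions \eqref{eq:lip} hold with $V_x=C(k+\kappa|x|)$, and
\[
 V/T\le C(k+\kappa N)/(kD)\le CL\bigl(H^{-1}+A^{3/2}\sqrt H/K\bigr).
\]
Hence $H(V/T)^2$ is as small as we please when $\esi$ is small. Lemma~\ref{lm:norm} gives $\fin\ge1-\alpha/(2H)$ and $\fout\le1$, as required.

(ii) In this part and the next, we may assume that $\#\partial^+X\le2z$. Define $v$ in the same way from $(m-i)(n-j)+mn/4$, and take $\beta=0$, $\kappa=m$, $V_x=2mn$. By \eqref{eq:tel}, $\Delta(\mu)\ge mn/10-2n\deg\mu$. Lemma~\ref{lm:norm} gives $\fin(\mu)\le1-c/\deg\mu+C/K$ and $\fout\ge1-e^{-cD}$ for degrees at least $D$. By \eqref{eq:cube}, half of the elements of $X$ have degree $O(H)$. Hence so do at least $z/2$ elements of $\partial^+X$. Summing $\fin$ over $\partial^+X$, we obtain (ii).

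(iii) We first remove the elements of large degree. Let $X_j$ be the set of elements of $X$ of degree at least $j$. A matching of $X$ into $\partial^+X$ shows that $\#\partial^+X_j\le\#X_{j-4}+\exc(X)$. By \eqref{eq:cube}, $\#X_j\le\frac12\#\partial^+X_j$ for $j\ge CH$. Iterating, we find $j=O(H)$ with $\#X_j\le\exc(X)$. Deleting $X_j$ at most doubles $\exc(X)$. So we may assume that all degrees on $X$ are $O(H)$.

Choose sites $t'<t$ at random; in case M choose only $t$, and put $t'=1$. Discard the elements with a corner within distance $3$ of a chosen site. Let $X'$ consist of the remaining elements that have a hole at $t$ and, in case L, a particle at $t'$. Since $k\le(R+1)/2$, each element has these letters with probability at least $c$. So for some choice, $\#X'\ge cz$ and only $O(zH/K)$ elements are discarded. The shadow of the other remaining elements is disjoint from $\partial^+X'$. Hence $\exc(X)\ge\exc(X')-O(zH/K)$.

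For $\lb\in X'$, the subword on $[t',t]$ represents a partition $\nu$, which is strict in case M. Let $\sigma\lb$ be obtained by adding a box to the first row of $\nu$. Let $e$ be the number of edges from $X'$ to $\partial^+X'\setminus\sigma X'$. Then $e\le CH\exc(X')$.

The element $\lb$ is determined by its letters outside $[t',t]$ together with $\bar\nu=(\nu_2,\nu_3,\dots)$. Sum \eqref{eq:tel}, with $v=1$ and the diagram $\bar\nu$, over $\lb\in X'$. We see that there are at least $\#X'/2$ ways to add a box to some $\bar\nu$ so that the resulting data do not come from $X'$. Each of them gives an edge counted by $e$, unless $\lb$ is {\it blocked}, i.e., the second row of $\nu$ cannot grow.

Let $s$ be the number of elements of $\eP_{k-1}$ with a single upper cover. Any other blocked $\lb$ has an upper cover in which the first two rows of $\nu$ are unchanged. This cover is not in $\sigma X'$, except possibly in case M with $\nu=(1)$; it is then the image of a blocked element with $\nu=\varnothing$. So the number of blocked elements is at most $CH(s+e)$, and $\#X'\le CH(s+H\exc(X'))$.

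It remains to bound $s$. In case L, such an element is the complement of a rectangle of area $R-k+1$. In case M its word is $1^a0^b1^{n-a-b}$ with $b(2a+b+1)=2(R-k+1)$. The divisor bound gives $s\le K^{0.005}$, and (iii) follows.
\end{proof}

For $Z\subset\eP_k$, put
\begin{equation}\label{eq:G}
 G(Z)=d-\df(\eP_k\setminus Z)=\min_{X\subset\eP_{k-1}}\bigl(\#(Z\cup\partial^+X)-\#X\bigr).
\end{equation}
This is the rank function of the matroid whose bases are the sets left unmatched when $\eP_{k-1}$ is matched into $\eP_k$. Fix $\alpha=c_0/20$, and take $C_3$ large. Put $z_*=\lceil4K^{0.01}\rceil$ and $E=e^{\esi K}$. Here $\esi$ is so small that Proposition~\ref{prop:small} and the inequality $\Phi(z)\ge\delta z$ hold for $2\le z\le E^2$, and that $d\ge E^2$ for $k\le R/2$ (Lemma~\ref{lm:d}). We apply Proposition~\ref{prop:large} to sets of cardinality at least $\sqrt E$, and decrease the constant in $\tau$ if necessary.

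\begin{cl}\label{cl:main}
Let $k\le R/2$, $Z\subset\eP_k$ and $z=\#Z\le\ell_k/2$. Then $\df(Z)\le(\delta-\tau(z))_+z+\sqrt E$, and
\begin{itemize}
\item[(a)] if $z\le z_*$, then $\df(Z)=0$;
\item[(b)] if $z_*\le z\le E$, then $\df(Z)\le\Phi(z)$ and $G(Z)\ge3\Phi(z)+\sqrt z$;
\item[(c)] if $z\ge E$, then $G(Z)\ge\min\bigl((\delta+\tau(z))z,\ 0.55\,d\bigr)$.
\end{itemize}
In particular, $G(Z')-\df(Z)\ge K^{0.005}$ whenever $\#Z'=z\ge z_*$.
\end{cl}
\begin{proof}
The bounds for $\df$ are immediate. Let $X$ attain the minimum in \eqref{eq:G}. If $\#X\le z/4$, then $G(Z)\ge3z/4$. If $X$ has density above $2/3$, then $Z_1=\eP_k\setminus\partial^+X$ has density at most $0.4$, and $\exc(X)\ge d-\df(Z_1)\ge0.55\,d$. In the remaining case, write $G(Z)=\exc(X)+\#(Z\setminus\partial^+X)$ and use the two propositions.
\end{proof}

\section{Construction of symmetric chains}\label{sec:chains}

\subsection{One step}
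At {\it stage\/} $k$, we have a partition of the ranks $k,\dots,R-k$ into symmetric chains. The $\ell_k$ chains that reach rank $k$ are {\it live}. They are identified with $\eP_k$ in two ways: by their lower ends, and by the complements of their upper ends. Thus we have functions $\df,G$ for one side and $\df',G'$ for the other, all defined on sets of live chains. To reach stage $k-1$, we must stop $d$ live chains and prolong the others at both ends.

Suppose that the prolongation of a set $A$ of live chains is prescribed. Define $\df_A$ and $G_A$ as before, after deleting the elements of these chains from both levels. Clearly $\df_A\le\df+\#A$ and $G_A\ge G-\#A$. By the matroid intersection theorem \cite[Theorem\,41.1]{sch}, the step is possible if and only if $\df_A(Z)+\df'_A(Z')\le d$ for every partition of the other live chains into sets $Z,Z'$. It therefore suffices to check that
\begin{equation}\label{eq:step}
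 \df_A(Z)\le G'_A(Z)\quad\text{and}\quad\df'_A(Z)\le G_A(Z)\qquad\text{whenever } \#Z\le\ell_k/2 .
\end{equation}
For $A=\varnothing$ and $k$ large, this holds by Corollary~\ref{cl:main}.

\subsection{The low ranks}\label{subs:low}
Let $k\le m/2$, and let $\eQ$ be the lattice of all partitions (strict ones in case M). The {\it position\/} of $\lb$ is $\bar\lb=(\lb_2,\lb_3,\dots)\in\eQ$. It determines $\lb$ within its level, and all positions of size at most $k/3$ occur in both $\eP_{k-1}$ and $\eP_k$. Adding a box to the first row is an injection $\sigma:\eP_{k-1}\to\eP_k$ that preserves positions.

For large $k$, every element of $\eP_{k-1}$ has a second upper cover, except the staircase $\pi=(a,a-1,\dots,1)$ in case M. We call $k$ {\it exceptional\/} if $\eP_{k-1}$ contains this element. If $X\ne\varnothing,\{\pi\}$, then $\exc(X)\ge1$. Indeed, take $\lb\in X\setminus\{\pi\}$ with $|\bar\lb|$ maximal. If $\exc(X)=0$, then its upper covers are exactly $\sigma\lb$ and $\sigma\pi$. But this forces $\lb=(a+1,a-1,\dots,2)$, which has three upper covers. Hence the matroid with rank function $G$ has at most one loop, and none unless $k$ is exceptional.

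Fix $k_0$ such that all preceding and subsequent estimates for large $k$ hold for $k\ge k_0$. Let $k_1$ be much larger than $k_0$. Put $s(k)=\lceil K\log^2K\rceil$ and
\[
 \EuScript T=\{\nu\in\eQ : |\nu|\le k_1-5s(k_1),\ \nu_1\le s(k_1)\},\qquad N=\#\EuScript T .
\]
This is a lower ideal of $\eQ$. By Corollary~\ref{cl:typ} and the bound $\delta\le C/K$,
\begin{equation}\label{eq:dens}
 N\ge\ell_{k_1}\exp(-C\log^2k_1).
\end{equation}
Finally, let $m$ be much larger than $k_1$, and put $k_2=\lfloor m/2\rfloor$. We prescribe a set $A$ of $N$ chains down to stage $k_1$. This takes three phases.

\subsection{From the middle to stage $k_2$}
Let $D=\lceil n^{0.02}\rceil$. We claim that there are $N$ disjoint saturated chains from rank $k_2$ to rank $R-k_2$, all of whose elements have at least $D/4$ upper covers.

Let $\zeta$ be the element of rank $k_2-D$ that consists of the boxes with $i+j<D$ and some further boxes in the first row. Go from $\zeta$ to $\zeta^*$ by filling the antidiagonals one after another, each from one end to the other. Up to rank $R-k_2$, every element of this chain has at least $D/3$ addable boxes inside $\zeta^*$.

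Suppose that the chain meets a given set of fewer than $N$ elements with ranks in $[k_2,R-k_2]$, say at $\mu$. Choose another box that is addable to the predecessor of $\mu$ and lies in $\zeta^*$, and add it at that moment, keeping the order of the other boxes. Different choices create disjoint sets of new elements. So one of them removes $\mu$ and creates no new intersection. The numbers of addable boxes drop by at most one. After fewer than $N$ such changes, the chain avoids the given set. Menger's theorem now provides the $N$ chains, inside the interval $[\zeta,\zeta^*]$. They are the beginning of $A$.

We check \eqref{eq:step} for $k>k_2$. For $\#Z\ge z_*$ it follows from the last assertion of Corollary~\ref{cl:main}, since $K^{0.005}\ge2N$. A set of at most $z_*$ elements whose shadow meets $A$ contains an element of degree at least $D/4-2$, so its shadow has more than $z_*+N$ elements. Together with Corollary~\ref{cl:main}(a),(b), this gives $\df_A(Z)=0\le G_A(Z)$ for $\#Z\le z_*$, on both sides.

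If $R$ is even, we start from the singletons of the middle level. If $R$ is odd, we need a perfect matching of the two middle levels that extends $A$. By symmetry, it suffices to check Hall's condition for sets $X$ of density at most $2/3$ in the lower one. For $\#X\le z_*$ we argue as above. For larger sets, $\exc(X)\ge N$ by Propositions~\ref{prop:large} and~\ref{prop:small}.

\subsection{Switches}
This phase lasts $o(m)$ steps, so \eqref{eq:step} still holds for $\#Z\ge z_*$. On each side, regard the positions of the chains of $A$ as {\it tokens\/} in $\eQ$. They have size $O(D^2)$. A token stays in place when its chain is prolonged by $\sigma^{-1}$; alternatively, it can move to a lower cover.

A set $S$ of tokens is {\it open\/} if every element of $\eQ\setminus S$ has an upper cover outside $S$. A {\it move\/} is a prolongation that replaces $S$ by $(S\setminus\{\nu\})\cup\{\nu'\}$, where some infinite saturated chain starting at $\nu$ avoids $S\setminus\{\nu\}$.

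\begin{lm}\label{lm:move}
A step is possible if all tokens stay in place. If $k$ is not exceptional, a step is also possible with a move on one side, provided that the tokens on the other side stay in place and form an open set.
\end{lm}
\begin{proof}
Let $\#Z\le z_*$. Choose $t\in[k/5,k/3]$ that is not the size of a position in $Z$. Match the elements with smaller positions by $\sigma^{-1}$, and the others by Corollary~\ref{cl:main}(a). This shows that $\df_A(Z)=0$ on a resting side and $\df_A(Z)\le1$ on a moving side. On a resting side, $\sigma$ shows that $G_A\ge0$. The first assertion follows.

For the second, let $X$ be a non-empty subset of $\eP_{k-1}$ that avoids $A$, and take $\lb\in X$ with $|\bar\lb|$ maximal. On the resting side, $\lb$ has an upper cover outside $A\cup\sigma X$. This holds by openness if $|\bar\lb|\le k/10$, and because $k$ is not exceptional otherwise. So $G_A(Z)\ge1$ on this side for $Z\ne\varnothing$.

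On the moving side, $\sigma X$ meets $A$ only if $\nu$ is a position in $X$, and then in one element. If $|\bar\lb|>k/10$, the preceding argument supplies a replacement for that element. Otherwise the first position on the infinite chain that does not occur in $X$ supplies one. So $G_A\ge0$ on this side.
\end{proof}

Suppose that every token has more than $N+2$ upper covers. Then every element of $\eQ$ has an upper cover that is not a token. Let $N$ targets be given, all strictly below all tokens. We can carry the tokens to the targets one at a time, always taking a minimal waiting token to a minimal free target along a saturated chain. Each step is a move: the required infinite chain retraces the path and then continues upwards, avoiding the waiting tokens. If the tokens form an antichain, they may leave in any order, so we can prescribe which token goes to which target.

Fix a partition with many rows and large gaps between them, both in terms of $N$. Varying its first two rows gives a large piece of $\mathbb Z^2$ in $\eQ$. It lies below all tokens, and its elements have more than $N+2$ upper covers. On the lower side, carry the tokens to an antichain near the top of this piece. From there, bring any three prescribed tokens to $\nu+e_1+e_2$, $\nu+e_1$, $\nu+e_2$, leaving $\nu$ free. The move that vacates $\nu+e_1+e_2$ and fills $\nu$ can be made in two ways:
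\[
 \nu+e_1+e_2\to\nu+e_i,\quad\nu+e_i\to\nu,\quad\text{the third token stays}\qquad(i=1,2).
\]
They use the same elements of $\eP$ and differ by a $3$-cycle of chains. We call this a {\it switch}, and provisionally take $i=1$. Then we carry the tokens to a lower antichain and repeat.

We make $N$ rounds, each containing two consecutive switches for every triple of chains. Every even permutation of $A$ is a product of at most $N$ three-cycles. Hence {\it by resetting the switches, the parts of the chains of $A$ below them can be reattached according to any even permutation}.

To end the phase, carry the lower tokens to $\EuScript T$. A lower ideal is open, so we can then do the same with the upper tokens.

\subsection{Down to stage $k_1$}
Now all tokens stay in $\EuScript T$. Since $\EuScript T$ is a lower ideal, the upper shadow of a set avoiding $A$ avoids $A$. Hence $G_A\ge G$.

To bound $\df_A$, put $s=s(k)$. The elements $\lb$ of $A$ in the two levels have $\lb_1>4s$ and $\lb_2\le s$. Choose independent integers $t_1\in[3s,4s]$ and $t_2\in[s,2s]$, with probabilities proportional to $e^{\delta t_1/10}$ and $e^{-\delta t_2/10}$. Let $Z_0$ consist of the $\lb\in Z$ with $\lb_1\le t_1$ or $\lb_2\ge t_2+2$. Among the other elements of $Z$, discard those with $\lb_1=t_1+1$ or $\lb_2=t_2+1$, and match the rest by $\sigma^{-1}$. Their images, the set $\partial^-Z_0$, and $A$ are pairwise disjoint.

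Since $\delta\ge c/K$, a given $\lb$ is discarded with probability at most $\frac\delta5\mathbb P(\lb\notin Z_0)+K^{-10}$. Thus, for $z=\#Z$,
\[
 \df_A(Z)\le\mathbb E\bigl[\df(Z_0)+\tfrac\delta5(z-\#Z_0)\bigr]+K^{-10}z .
\]
In the cases (a), (b), (c) of Corollary~\ref{cl:main}, the right-hand side is less than $1$, $2\Phi(z)$, $\delta z$, respectively. Hence \eqref{eq:step} holds, and we reach stage $k_1$.

\subsection{Stopping the other chains}
From now on nothing is prescribed. Let $B$ be the set of live chains outside $A$. Put
\[
 b=(\#B-2)_+/\ell_k,\qquad a=\min(1-b,\ 1/2),\qquad\gamma=c\,k^{-1}a\log(1/a).
\]

\begin{lm}\label{lm:kill}
Let $k_0<k\le k_1$ and $\log(1/a)\le\sqrt K$. Then the step can be made so that at least $(\delta+\gamma)(\#B-2)$ chains of $B$ stop. If $k$ is not exceptional, $\#B-2$ can be replaced by $\#B$.
\end{lm}
\begin{proof}
The sets of chains that can be stopped are the common bases of the matroids with rank functions $G$ and $G'$. We use Frank's weight splitting theorem \cite{fr}. It says that there are integer-valued functions $f,f'$ with $f+f'=1_B$ such that the largest number of elements of $B$ in a common base equals the maximal $f$-weight of a base of the first matroid plus the maximal $f'$-weight of a base of the second. By the greedy algorithm, this sum is
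\[
 \sum_{j\in\mathbb Z}\bigl(G(Z_j)+G'(Z'_j)-d\bigr),\qquad Z_j=\{f\ge j\},\quad Z'_j=\{f'\ge1-j\}.
\]
Here $Z_j\cup Z'_j$ is the set of all live chains, and the sets $B_j=Z_j\cap Z'_j$ partition $B$. Every summand is non-negative, because a common base exists. By \S\,\ref{subs:low}, it suffices to show that the $j$-th summand is at least $(\delta+\gamma)\#B_j$, unless $B_j$ consists of a loop of one of the matroids.

By symmetry, assume that $z=\#Z_j\le\#Z'_j$. The summand equals $G(Z_j)-\df'(Z_j\setminus B_j)$. First let $z\le\ell_k/2$. In the cases (a), (b), (c) of Corollary~\ref{cl:main}, the summand is at least $1$ (if $B_j$ contains a non-loop), $2\Phi(z)$, and $\delta\,\#B_j+\tau(z)z-\sqrt E$, respectively. Each of these bounds is sufficient.

Now let $z>\ell_k/2$. The summand is $d$ minus the deficiencies of the complements of $Z_j$ and $Z'_j$. Their cardinalities $z_1,z_2$ are less than $\ell_k/2$, and $z_1+z_2=\ell_k-\#B_j\ge a\ell_k-2$. By Corollary~\ref{cl:main}, the summand is at least
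\[
 \delta\,\#B_j+\tau(z_1)z_1+\tau(z_2)z_2-2\sqrt E\ \ge\ \delta\,\#B_j+\gamma\ell_k .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:M} and \ref{thm:L}]
A step made as in Lemma~\ref{lm:kill} multiplies $b$ by at most $1-\gamma$. While $b>1/2$, it therefore multiplies $\log(1/(1-b))$ by at most $1-c/k$. By \eqref{eq:dens}, this logarithm is $O(\log^2k_1)$ at stage $k_1$. So $b\le1/2$ at some stage $k\ge k_1/(\log k_1)^C$, and the hypothesis of the lemma holds throughout. After that, every step multiplies $b$ by at most $1-c/k$. Since $\sum1/k$ diverges, for $k_1$ large we have $\#B\le2$ at stage $k_0+3$. At least two of the next three steps are not exceptional. Hence {\it all live chains at stage $k_0$ belong to $A$}.

Prolong the lower end of each live chain by $\sigma^{-1}$ as far as possible, and do the same, independently, with its upper end. The chains now partition $\eP$. For each $k\le k_0$, equally many of the prolonged chains begin at rank $k$ and end at rank $R-k$. So some permutation of their lower parts makes all of them symmetric. At least two of them begin at rank $k_0$, hence this permutation can be chosen even. Extend it by the identity to the other chains of $A$, and realise it by resetting the switches. The result is an \textsf{scd} of $\eP$.
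\end{proof}

\begin{thebibliography}{99}

\bibitem{an} {\sc I.~Anderson}. {\it Combinatorics of finite sets}. Oxford Univ. Press, 1987.

\bibitem{blm} {\sc S.~Boucheron, G.~Lugosi} and {\sc P.~Massart}. {\it Concentration inequalities}. Oxford Univ. Press, 2013.

\bibitem{dh} {\sc V.~Dhand}. Tropical decomposition of Young's partition lattice, {\it J. Algebraic Combin.} {\bf 39} (2014), 783--806.

\bibitem{do} {\sc R.~Dorward}. On the number of symmetric chain decompositions of the minuscule lattices $L(m,n)$ and $M(n)$, arXiv:2606.15891.

\bibitem{fr} {\sc A.~Frank}. A weighted matroid intersection algorithm, {\it J. Algorithms} {\bf 2} (1981), 328--336.

\bibitem{ga} {\sc J.~G\"artner}. Convergence towards Burgers' equation and propagation of chaos for weakly asymmetric exclusion processes, {\it Stochastic Process. Appl.} {\bf 27} (1988), 233--260.

\bibitem{gr} {\sc J.R.~Griggs}. Sufficient conditions for a symmetric chain order, {\it SIAM J. Appl. Math.} {\bf 32} (1977), 807--809.

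\bibitem{li} {\sc B.~Lindstr\"om}. A partition of $L(3,n)$ into saturated symmetric chains, {\it European J. Combin.} {\bf 1} (1980), 61--63.

\bibitem{or} {\sc A.M.~Odlyzko} and {\sc L.B.~Richmond}. On the unimodality of some partition polynomials, {\it European J. Combin.} {\bf 3} (1982), 69--84.

\bibitem{oh} {\sc K.M.~O'Hara}. Unimodality of Gaussian coefficients: a constructive proof, {\it J. Combin. Theory Ser.~A} {\bf 53} (1990), 29--52.

\bibitem{pp} {\sc I.~Pak} and {\sc G.~Panova}. Bounds on certain classes of Kronecker and $q$-binomial coefficients, {\it J. Combin. Theory Ser.~A} {\bf 147} (2017), 1--17.

\bibitem{pa} {\sc D.~Panyushev}. Properties of weight posets for weight multiplicity free representations, {\it Moscow Math. J.} {\bf 9} (2009), 867--883.

\bibitem{ri} {\sc W.~Riess}. Zwei Optimierungsprobleme auf Ordnungen, {\it Arbeitsber. Inst. Math. Masch. Datenverarb.} (Erlangen) {\bf 11} (1978).

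\bibitem{rrs} {\sc V.~R\"odl, A.~Ruci\'nski} and {\sc E.~Szemer\'edi}. A Dirac-type theorem for $3$-uniform hypergraphs, {\it Combin. Probab. Comput.} {\bf 15} (2006), 229--251.

\bibitem{ro} {\sc B.~Ros\'en}. Asymptotic theory for order sampling, {\it J. Statist. Plann. Inference} {\bf 62} (1997), 135--158.

\bibitem{sch} {\sc A.~Schrijver}. {\it Combinatorial optimization}, Vol.~B. Springer, 2003.

\bibitem{st} {\sc R.P.~Stanley}. Weyl groups, the hard Lefschetz theorem, and the Sperner property, {\it SIAM J. Algebraic Discrete Methods} {\bf 1} (1980), 168--184.

\bibitem{w5} {\sc X.~Wen}. A symmetric chain decomposition of $L(5,n)$, arXiv:2212.02700.

\bibitem{w6} {\sc X.~Wen}. A symmetric chain decomposition of $L(6,n)$, arXiv:2604.23042.

\bibitem{we} {\sc D.B.~West}. A symmetric chain decomposition of $L(4,n)$, {\it European J. Combin.} {\bf 1} (1980), 379--383.

\end{thebibliography}
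\end{document}
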